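\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{{\bf H}^2}
\newcommand{\SLt}{\widetilde{{\rm SL}_2(\R)}}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\sh}{{\rm sh}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\e}{{\bf e}}

\begin{document}

\title{Chern Simons theory and the irrationality of the Seifert volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Seifert volumes of closed irreducible $3$-manifolds span an infinite dimensional vector space over $\Q$. In particular the Seifert volume need not be a rational multiple of $\pi^2$, which answers a question of Derbez, Liu and Wang.

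The proof has two parts. We first compute the Seifert volume exactly for a family of manifolds with hyperbolic pieces. We then show that a Chern Simons function of a knot, unless it is a quadratic polynomial, takes many linearly independent values at the rational points of almost every given denominator.

As a consequence, a closed oriented $3$-manifold has positive simplicial volume if and only if some finite cover has a Seifert representation whose volume is not in $\Q\pi^2$. Moreover almost every cyclic branched cover of the knot $5_2$ carries a flat ${\rm SU}(2)$-connection with irrational Chern Simons invariant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $N$ be a closed oriented $3$-manifold and let $G={\rm Iso}_e\SLt$ be the identity component of the isometry group of the Seifert geometry. A representation $\rho\colon\pi_1N\to G$ has a volume $\vol(N,\rho)\in\R$, whose definition is recalled in Section 2. As in \cite{DW}, we write $\vol(N,G)$ for the set of the numbers $|\vol(N,\rho)|$, and we use the same notation for $\PSL(2;\C)$. The largest element of $\vol(N,G)$ is the \emph{Seifert volume} $SV(N)$ of Brooks and Goldman. The simplicial volume is denoted by $\|N\|$. We shall use the following known results.

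\begin{theorem}\label{known}
Let $N$ be a closed oriented $3$-manifold.

(1) The set $\vol(N,G)$ is finite, and the volume is constant along paths of representations \cite{BG1,BG2,DLSW2}.

(2) For any map $f\colon M\to N$ of closed oriented $3$-manifolds, $\vol(M,\rho\circ f_*)=\deg f\cdot\vol(N,\rho)$.

(3) If $\|N\|=0$, then $\vol(N,G)\subset\Q\pi^2$. See \cite{Re,DW} for Seifert manifolds and \cite{DLW2} for graph manifolds; volumes add under connected sums.

(4) If $\|N\|>0$, then every closed oriented $3$-manifold is the target of a degree one map from a finite cover of $N$ \cite{Su}.
\end{theorem}

Derbez and Wang \cite{DW} asked how to find the non-zero elements of $\vol(N,G)$ and what they say about $N$. The existence of such elements in finite covers has since been settled \cite{DLW1,DLSW1}. Much less is known about the numbers themselves when $N$ has a hyperbolic piece. The first question below is raised in the introduction of \cite{DLW2}.

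\begin{question}\label{Q}
(1) Is there a closed oriented $3$-manifold whose Seifert volume is not a rational multiple of $\pi^2$?

(2) Does the arithmetic nature of the volumes of representations detect the hyperbolic pieces of $N$?
\end{question}

Both answers are positive. Throughout, the \emph{rank} of a set of numbers is the dimension of the $\Q$-vector space it spans.

\subsection{Seifert volumes of non-geometric manifolds}

\begin{theorem}\label{main}
The set of Seifert volumes of closed oriented irreducible $3$-manifolds has infinite rank. In particular, infinitely many of these volumes are incommensurable with $\pi^2$ and with each other.
\end{theorem}

The examples come with a closed formula. Define $t_0\in(0,1/4)$ by $2\cos2\pi t_0=3/2$. For $0<t\le t_0$ let $s\in(1,3/2]$, $u$ and $\lambda(t)$ be given by
\begin{equation}\label{lambda}
u=\frac1{s-1}+\frac1{s-2},\qquad s+u=2\cos2\pi t,\qquad
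\lambda(t)=\frac2\pi\arctan\Big(\frac{u}{u+2}\cot\pi t\Big).
\end{equation}
We will see that $\lambda$ decreases from $1$ to $0$. Let $\mu\colon[0,1)\to(0,t_0]$ be its inverse and put $\Psi(x)=\int_0^x\mu$.

\begin{proposition}\label{formula}
Let $0<b<q$ be integers with $b$ even. There are closed oriented irreducible $3$-manifolds $N_g$, $g\ge1$, whose hyperbolic pieces are $q$ copies of the exterior of the knot $5_2$, such that for all large $g$
$$SV(N_g)=4\pi^2\big(b^2+4b(g-1)+2q\,\Psi(b/q)\big).$$
\end{proposition}

\begin{remark}
Computing the volume of a given representation by cutting along tori goes back to Kirk and Klassen \cite{KK} and to Khoi \cite{Kh}. Extending representations across Seifert pieces is the technique of \cite{DW}. The point of Proposition \ref{formula} is that $SV$ is a maximum: the Seifert pieces are chosen so as to force that maximum to occur at a prescribed representation.
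\end{remark}

\subsection{Volumes of coverings}

Let $\Sigma_q(K)$ be the $q$-fold cyclic cover of $S^3$ branched along a knot $K$. It is hyperbolic when $K$ is hyperbolic and $q$ is large. We say that a property holds for \emph{almost every} $q$ if, for each $\varepsilon>0$, it fails for only $O(Q^\varepsilon)$ integers $q\le Q$.

\begin{theorem}\label{covers}
Fix $\delta\ge1$. Each of the following holds for almost every $q$.

(1) The set $\vol(\Sigma_q(5_2),G)$ has rank greater than $\delta$.

(2) The Chern Simons invariants of the flat ${\rm SU}(2)$-connections on $\Sigma_q(5_2)$ span a subspace of $\R/\Q$ of dimension greater than $\delta$.

(3) For a given hyperbolic knot $K$, the set $\vol(\Sigma_q(K),\PSL(2;\C))$ has rank greater than $\delta$.
\end{theorem}

The existence of one irrational value in (2) is a problem going back to Cheeger and Simons \cite{CS}, recorded as open in \cite{MNT}. From (1) we get the answer to Question \ref{Q} (2).

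\begin{corollary}\label{dichotomy}
A closed oriented $3$-manifold $N$ has positive simplicial volume if and only if $\vol(\widetilde N,G)\not\subset\Q\pi^2$ for some finite cover $\widetilde N$. In that case the ranks of the sets $\vol(\widetilde N,G)$ are unbounded.
\end{corollary}

\subsection{Chern Simons functions at rational points}

Write $\e(t)=e^{2\pi it}$. Along a curve of representations of a knot group, the derivative of the Chern Simons invariant with respect to one peripheral angle is the other one. The exponentials of the two angles are algebraically dependent. This is all that our arithmetic result requires.

\begin{theorem}\label{arith}
Let $f$ be a complex valued real analytic function on an open interval $I\subset\R$. Suppose that the function $\e(f'(t))$ is algebraic over $\Q(\e(t))$ and that $f''$ is not a rational constant. Then for each $\delta\geq1$ and almost every $q$, the set $f(I\cap\frac1q\Z)$ has rank greater than $\delta$.
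\end{theorem}

\begin{remark}
The functions in Theorem \ref{arith} are of dilogarithmic type. The closest results we know are the linear independence of $1,\zeta(2),L(2,\chi_{-3})$ \cite{CDT} and the lower bounds of \cite{Lai} for the rank of Hurwitz zeta values. Neither applies to Question \ref{Q}.

Our proof exploits the fact that there are about $d^2$ roots of unity of degree at most $d$. It combines this with classical tools: $G$-function estimates \cite{Bo}, interpolation determinants \cite{La}, and Shidlovsky's lemma at several points \cite{BB}, applied to a subsystem of extremal slope in the spirit of \cite{FW}. Points of growing degree were used in transcendence theory by Bertrand \cite{Be}.
\end{remark}

\begin{remark}
The method does not single out one manifold with irrational volume, and it does not give transcendence. The manifolds in Proposition \ref{formula} are not hyperbolic. Theorem \ref{covers} gives no information on the discrete faithful representation taken alone.
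\end{remark}

\subsection{Organization of the paper}
Section 2 contains background on the Seifert geometry, and Section 3 describes the representations of the knot $5_2$. Proposition \ref{formula} is proved in Section 4, where Theorem \ref{main} is deduced from Theorem \ref{arith}. Section 5 treats Theorem \ref{covers} and Corollary \ref{dichotomy}. Sections 6 and 7 prove Theorem \ref{arith} and use nothing from the earlier sections.

\section{Volume of representations in Seifert geometry}

\subsection{The isometry group}
Fix $o\in\Hy$. Let $\sh(s)$, $s\in\R$, be the one-parameter subgroup of $\SLt$ covering the rotations of angle $2\pi s$ about $o$. The orbit map $\SLt\to\Hy$ is a principal $\R$-bundle for right multiplication by $\sh(s)$. The group $G=\R\times_\Z\SLt$ is generated by these right multiplications, which form its center $\R$, and by the left multiplications. The projection of a representation $\rho$ to $\PSL(2;\R)=G/\R$ is written $\bar\rho$. We need three facts.

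(a) Commutators in $G$ are commutators of elements of $\SLt$.

(b) The centralizer of a non-trivial element of $\PSL(2;\R)$ is a one-parameter subgroup. Its preimage in $G$ is connected and abelian.

(c) For $g\ge1$, the element $\sh(s)$ is a product of $g$ commutators in $\SLt$ if and only if $|s|<2g-1$. This is the Milnor--Wood inequality in the form of \cite{EHN}.

\subsection{The volume form}
There is a left invariant coframe $\vartheta,\phi_1,\phi_2$ on $\SLt$ such that $\vartheta$ is $G$-invariant and equals $ds$ on the fibers, $\phi_1$ and $\phi_2$ vanish on the fibers, and
\begin{equation}\label{structure}
d\vartheta=\phi_1\wedge\phi_2,\qquad d\phi_1=c\,\vartheta\wedge\phi_2,\qquad d\phi_2=-c\,\vartheta\wedge\phi_1
\end{equation}
for a constant $c\ne0$. The form $d\vartheta$ is the pull-back of an invariant $2$-form $\omega$ on $\Hy$. The volume form is $4\pi^2\vartheta\wedge d\vartheta$, so that the unit tangent bundle of a closed surface of genus $g\geq 2$ has volume $4\pi^2(2g-2)$.

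Given $\rho\colon\pi_1N\to G$, choose a smooth $\bar\rho$-equivariant map $\bar D$ from the universal cover of $N$ to $\Hy$. The fibers being contractible, $\bar D$ lifts to a $\rho$-equivariant map $D$ into $\SLt$. The form $\beta=D^*\vartheta$ descends to $N$, it satisfies $d\beta=\bar D^*\omega$, and
\begin{equation}\label{hopf}
\vol(N,\rho)=4\pi^2\int_N\beta\wedge d\beta .
\end{equation}
By Stokes' formula this number does not depend on the choices, any other primitive of $\bar D^*\omega$ may replace $\beta$, and the volume is invariant under bordisms over which $\rho$ extends.

We write $\beta(\gamma)$ for the integral of $\beta$ along a loop $\gamma$. If $\bar D$ is constant on a lift of $\gamma$, then $\beta(\gamma)$ is the translation length of $\rho(\gamma)$ on the corresponding fiber.

Finally, a reflection of $\Hy$ fixing $o$ lifts to an isometry of $\SLt$ which normalizes $G$ and changes $\vartheta$ into $-\vartheta$. Conjugating by it gives the \emph{mirror image} of a representation, which has the same volume.

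\section{Representations of the knot $5_2$}

\subsection{The Riley curve}
Let $E$ be the exterior of $5_2$. Its group is $\langle x,y\mid wx=yw\rangle$ with $w=(yx^{-1}y^{-1}x)^2$, and $m=x$ is a meridian. For a representation into ${\rm SL}(2;\C)$ we denote elements and their images by the same letters. We put
$$s={\rm tr}\,xy,\qquad u={\rm tr}\,xy^{-1}-2,\qquad\text{so that}\quad s+u={\rm tr}\,x^2.$$
By \cite{Ri} and \cite{HS}, an irreducible pair $x,y$ with equal traces defines a representation if and only if
\begin{equation}\label{riley}
u(s-1)(s-2)=2s-3,
\end{equation}
and the longitude, suitably oriented, is then
\begin{equation}\label{long}
l=\big(x^2-(1+u)\big)\big((1+u)x^2-1\big)^{-1}.
\end{equation}
An irreducible pair has $u\ne0$. We orient $E$ so that $(l,m)$ is a positive basis on $\partial E$. Since $H^2(E;\Z)=0$, every representation into $\PSL(2;\R)$ lifts to $\SLt$.

\begin{lemma}\label{reps}
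Let $\rho\colon\pi_1E\to G$ be a representation.

(1) If $\bar\rho(m)$ is hyperbolic or parabolic, then either $\rho(l)=1$ or $\bar\rho(l)$ is a negative real power of $\bar\rho(m)$.

(2) Suppose $\bar\rho(m)$ is the rotation of angle $2\pi t$ about $o$, with $0<|t|\le1/2$, and that $\bar\rho$ is not abelian. Then $|t|<t_0$. Each such $t$ occurs for exactly one representation $\bar\rho_t$, up to conjugation by rotations about $o$. We have $\rho(l)=\sh(\lambda(t))$ for $t>0$ and $\rho(l)=\sh(-\lambda(-t))$ for $t<0$.

(3) The function $\lambda$ is analytic on $(0,t_0]$, has negative derivative, and maps this interval onto $[0,1)$. The function $\e(\lambda(t))$ is algebraic over $\Q(\e(t))$, and $\lambda'$ is not a rational constant.
\end{lemma}

\begin{proof}
(1) If $\bar\rho$ is reducible, it fixes a point of $\partial\Hy$. The image of $\rho$ is then metabelian, and $\rho(l)=1$ because $l$ lies in the second derived subgroup.

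Otherwise $s,u$ are real and $s+u\ge2$. If $u<0$ then $s>2$, and (\ref{riley}) gives $u>0$. So $u>0$. If $x^2$ has an eigenvalue $z>1$, the corresponding eigenvalue of $l$ has modulus less than $1$, since
$$((1+u)z-1)^2-(z-1-u)^2=((1+u)^2-1)(z^2-1)>0.$$
If $x=\pm(1+n)$ with $n^2=0$, then (\ref{long}) gives $l=-(1-\frac{2(u+2)}{u}n)$. This proves (1).

(2) and (3). The images of $x$ and $y$ are rotations of angle $2\pi t$ about points at some distance $r>0$, and
$$u=4\sin^2(\pi t)\sinh^2(r/2)>0.$$
Thus $s=2\cos2\pi t-u<2$, and (\ref{riley}) forces $1<s<3/2$ and $u=\frac1{s-1}+\frac1{s-2}$. On $(1,2)$ both $u$ and $s+u$ have negative derivative with respect to $s$. On $(1,3/2]$ they decrease from $+\infty$ to $0$ and to $3/2$ respectively. Hence there is a solution exactly when $|t|<t_0$, and it determines $r$. Conversely this value of $r$ gives a representation, by (\ref{riley}). The representations for $t$ and $-t$ are mirror images.

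The distance $r$ is a smooth function of $\sqrt{t_0-t}$ vanishing at $t_0$. So $\bar\rho_t$, $0<t\le t_0$, is a smooth path in this parameter, ending at an abelian representation. Lift it to $\SLt$ with $m\mapsto\sh(t)$. The image of $l$ is $\sh(\lambda)$ for a continuous function $\lambda$ vanishing at $t_0$. By (a) it is the same for all lifts to $G$. Formula (\ref{long}) reads
$$e^{i\pi\lambda}=\frac{\e(t)-1-u}{(1+u)\e(t)-1},\qquad\text{that is}\qquad\tan\frac{\pi\lambda}2=\frac u{u+2}\cot\pi t .$$
This is (\ref{lambda}). It gives the algebraicity, the monotonicity and the range of $\lambda$. If $\lambda'$ were constant, it would equal $-1/t_0$. This number is irrational, because $\e(t_0)$ is a root of $2z^2-3z+2$ and hence is not a root of unity.
\end{proof}

\subsection{The volume of the knot exterior}
An equivariant map to $\Hy$ is called \emph{normal} if it is locally constant near the boundary. The following is a form of the variation formula of \cite{KK,Kh}.

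\begin{lemma}\label{variation}
For $0<t<t_0$ there is a normal $\bar\rho_t$-equivariant map $\bar D_t$ such that every primitive $\beta$ of $\bar D_t^*\omega$ on $E$ satisfies
$$\int_E\beta\wedge d\beta=\lambda(t)\,\beta(m)+2\int_t^{t_0}\lambda .$$
\end{lemma}

\begin{proof}
Let $x_1,x_2$ be coordinates on $\partial E$ dual to $m,l$, and let $\chi$ be a closed $1$-form on $E$ equal to $dx_1$ near $\partial E$. For the lifted path above, choose a smooth family of equivariant maps $D_t$ into $\SLt$, equal to $\sh(tx_1+\lambda x_2)$ near one boundary plane. We require that the projection $\bar D_t$ be constant for $t=t_0$. Let $\beta_t,\phi_1,\phi_2$ be the pull-backs of the coframe. Near $\partial E$ we have $\beta_t=t\,dx_1+\lambda\,dx_2$ and $\phi_1=\phi_2=0$. With our orientation,
\begin{equation}\label{chi}
\int_E\chi\wedge d\beta_t=-\int_{\partial E}\chi\wedge\beta_t=\lambda .
\end{equation}

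Put $V=\int_E\beta_t\wedge\phi_1\wedge\phi_2$, and denote by a dot the derivative in $t$. By (\ref{structure}), $\int_E\phi_j\wedge d\phi_j=-cV$ for $j=1,2$. Differentiating these two identities and integrating by parts gives
$$\int_E\beta_t\wedge\dot\phi_1\wedge\phi_2=\int_E\beta_t\wedge\phi_1\wedge\dot\phi_2=\dot V/2 .$$
The Leibniz rule for $V$ then gives $\int_E\dot\beta_t\wedge d\beta_t=0$.

The primitive $\beta^0=\beta_t-t\chi$ equals $\lambda\,dx_2$ near $\partial E$, so $\beta^0\wedge\dot\beta^0$ vanishes there. Therefore
$$\frac d{dt}\int_E\beta^0\wedge d\beta^0=2\int_E(\dot\beta_t-\chi)\wedge d\beta_t=-2\lambda .$$
The integral vanishes at $t_0$, which proves the lemma for $\beta^0$. Any other primitive is $\beta^0+\beta(m)\chi$ plus an exact form. The exact form contributes nothing, since $d\beta=0$ near $\partial E$, and we conclude by (\ref{chi}).
\end{proof}

\section{Manifolds with irrational Seifert volume}

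\subsection{Construction}
Fix $b$ and $q$ as in Proposition \ref{formula}. Let $Y$ be the exterior of the connected sum of $q$ copies of $5_2$. It is the union of copies $E_1,\dots,E_q$ of $E$ and of a composing space, that is, the product of a planar surface with a circle whose fiber is the common meridian $m$. Its longitude is $l=l_1\cdots l_q$, and $(l,m)$ is a positive basis on $\partial Y$.

Let $F$ be an oriented surface of genus $g\ge0$ with two boundary circles $\sigma_0,\sigma$. Let $F'$ be an oriented surface of genus $g'=b/2+1$ with one boundary circle. Put $P=F\times S^1$ and $P'=F'\times S^1$, with the product orientations and with fibers $h$ and $h'$. Define $N_g=Y\cup P\cup P'$ by the identifications
\begin{equation}\label{gluing}
m=\sigma_0,\quad l=h\quad\text{on }\partial Y,\qquad\qquad\partial F'=h,\quad h'=\sigma h\quad\text{on }\partial P'.
\end{equation}
Both gluings reverse the boundary orientations, so $N_g$ is oriented. Its pieces are irreducible and have incompressible boundary, so $N_g$ is irreducible.

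\subsection{Representations of bounded volume}

\begin{lemma}\label{bounded}
There is a constant $B$, independent of $g$, such that $|\vol(N_g,\rho)|\le B$ unless $\rho(h)$ is a non-trivial element of the center of $G$.
\end{lemma}

\begin{proof}
Suppose $\bar\rho(h)\ne1$. By (b), $\rho(\pi_1P)$ lies in a connected abelian group. Within this group we can deform to $1$ the images of the $2g$ handle generators of $F$, leaving $\rho$ unchanged on $Y$ and $P'$. The resulting representation factors through the pinching map $N_g\to N_0$. Hence $|\vol(N_g,\rho)|\le SV(N_0)$ by Theorem \ref{known} (1) and (2).

Suppose $\rho(h)=1$. Then $\rho$ extends over the bordism obtained by attaching $F\times D^2$ to $N_g\times[0,1]$ along $P\times\{1\}$. The other end of this bordism is the disjoint union of the Dehn fillings $Y(l)$ and $P'(h)$. Hence $|\vol(N_g,\rho)|\le SV(Y(l))+SV(P'(h))$.
\end{proof}

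\subsection{The remaining representations}

\begin{lemma}\label{remaining}
Let $g\ge1$. The volumes of the representations of $\pi_1N_g$ sending $h$ to a non-trivial central element are exactly the numbers
\begin{equation}\label{values}
4\pi^2\big(\xi^2+2\xi n+2j\,\Psi(\xi/j)\big),
\end{equation}
where $\xi,j,n$ are integers with $1\le\xi\le b$, $\ \xi<j\le q$ and $1-2g\le n\le2g-2$.
\end{lemma}

\begin{proof}
Let $\rho$ be such a representation. Since $h=\partial F'$ is a product of $g'$ commutators, (a) and (c) give $\rho(h)=\sh(\xi)$ for an integer $\xi\ne0$ with $|\xi|\le2g'-2=b$. Passing to the mirror image, we may assume $\xi>0$.

If $\bar\rho(h')$ were non-trivial, $\rho(\pi_1P')$ would be abelian by (b), and $\rho(h)$ would be trivial. So $\bar\rho(h')=1$, and therefore $\bar\rho(\sigma)=1$.

Next consider $\bar\rho(m)$. It is not trivial, since $m$ normally generates $\pi_1Y$ and $\rho(l)\neq1$. Suppose it is hyperbolic or parabolic. As $\bar\rho(l_1\cdots l_q)=1$, Lemma \ref{reps} (1) forces $\rho(l_i)=1$ for all $i$, which contradicts $\xi\ne0$. So after conjugation $\bar\rho(m)$ is a rotation about $o$, and the group of the composing space fixes $o$. Let $j$ be the number of indices $i$ for which $\bar\rho$ is non-abelian on $E_i$. By Lemma \ref{reps} (2), the rotation angle is $2\pi t$ with $0<t<t_0$, and
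$$\xi=j\lambda(t).$$
In particular $\xi<j\le q$.

We now choose $\bar D$. It is constant on the composing space and on the abelian pieces $E_i$, and it is given by Lemma \ref{variation} on the $j$ other pieces. On $P$ and $P'$ it factors through $F$ and $F'$ and is normal, which is possible because $\bar\rho(h)=\bar\rho(h')=1$. Let $\beta$ be as in (\ref{hopf}) and put $A=\beta(m)+\beta(\sigma)$. Every fiber of $P$ has period $\xi$, and every fiber of $P'$ has period $\beta(h')=\beta(\sigma)+\xi$. By Stokes' formula, $\int_Fd\beta=A$ and $\int_{F'}d\beta=\xi$. Integration along the fibers and Lemma \ref{variation} give
$$\int_P\beta\wedge d\beta=\xi A,\qquad\int_{P'}\beta\wedge d\beta=\xi(\beta(\sigma)+\xi),\qquad\int_Y\beta\wedge d\beta=\xi\beta(m)+2j\int_t^{t_0}\lambda .$$

The element $\rho(m\sigma)$ is a product of $g$ commutators. So it lies in $\SLt$, and it translates the fiber over $o$ by $A$. Thus it equals $\sh(A)$. It follows that $A=n+t$ with $n\in\Z$, and (c) gives $1-2g\le n\le2g-2$. Adding the three integrals, we find
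$$\frac{\vol(N_g,\rho)}{4\pi^2}=\xi^2+2\xi n+2j\Big(t\lambda(t)+\int_t^{t_0}\lambda\Big).$$
Integration by parts shows that the last bracket is $\Psi(\lambda(t))$. This is (\ref{values}).

Conversely, let $\xi,j,n$ be as in the statement and put $t=\mu(\xi/j)$. Represent $\pi_1Y$ in $\SLt$ with $m\mapsto\sh(t)$, using the lift of $\bar\rho_t$ on $j$ of the pieces and the abelian representation on the others. Then $l\mapsto\sh(\xi)$. Send $h$, $\sigma$, $h'$ to the central elements $\sh(\xi)$, $\sh(n)$, $\sh(n+\xi)$. By (c) this extends over $F$ and $F'$, and the volume is (\ref{values}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{formula}]
Put $\bar\mu(x)=\Psi(x)/x$. This function is decreasing, with values in $(0,1/4)$. Divided by $4\pi^2$, the number (\ref{values}) is
$$\xi^2+2\xi\big(n+\bar\mu(\xi/j)\big).$$
If it is negative, its absolute value is at most $\xi(4g-2-\xi)\le\xi^2+2\xi(2g-2)$, which is less than its value for $n=2g-2$. So the largest absolute value has $n=2g-2$.

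For $\xi<b$ the number is less than $\xi^2+2\xi(2g-1)<b^2+2b(2g-2)$. So the maximum has $\xi=b$, and then $j=q$ because $\bar\mu$ decreases. This maximum tends to infinity with $g$. By Lemma \ref{bounded}, it equals $SV(N_g)/4\pi^2$ for large $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Every rational number in $(0,1)$ can be written $b/q$ with $b$ even. If the Seifert volumes of irreducible manifolds had finite rank, then by Proposition \ref{formula} so would $\Psi((0,1)\cap\Q)$. But $\Psi'=\mu$, so $\Psi$ satisfies the hypotheses of Theorem \ref{arith} by Lemma \ref{reps} (3). This is a contradiction.
\end{proof}

\section{Volumes of representations of coverings}

\begin{proof}[Proof of Theorem \ref{covers}]
The manifold $\Sigma_q(K)$ is the Dehn filling, along $m^q$, of the $q$-fold cyclic cover of the knot exterior.

(1) Let $t=a/q\in(0,t_0)$. Lift $\bar\rho_t$ to $G$ by sending $m$ to the product of $\sh(t)$ with the central element $-t$. This lift kills $m^q$, so it defines a representation of $\pi_1\Sigma_q(5_2)$. Pull back $\bar D_t$ to the cover and extend it by a constant over the filling solid torus. The primitive $\beta^0$ from the proof of Lemma \ref{variation} extends over that solid torus as a closed form. So the volume is $-8\pi^2q\,f(a/q)$, where $f(t)=\int_{t_0}^t\lambda$. Theorem \ref{arith} applies to $f$ by Lemma \ref{reps} (3).

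(2) The formulas (\ref{lambda}) continue $\lambda$ analytically to an interval $(t_0,t_1)$, on which $s>3/2$ and $u<0$. There the representations are conjugate into ${\rm SU}(2)$: the generators act as rotations of $S^2$ about points at distance $r$, with $u=-4\sin^2(\pi t)\sin^2(r/2)$. The elements $m$ and $l$ have eigenvalues $\e(t/2)$ and $\e(\lambda/2)$ on a common eigenline. For $t=2a/q$ we obtain a flat connection on $\Sigma_q(5_2)$.

We use the formula of Kirk and Klassen \cite[Theorem 4.2]{KK}. Consider a piecewise smooth path of ${\rm SU}(2)$-representations of the exterior of a knot in a closed manifold, along which the meridian and the longitude have eigenvalues $\e(\alpha_1)$ and $\e(\alpha_2)$. If both ends kill the meridian, their Chern Simons invariants differ by $\pm2\int\alpha_2\,d\alpha_1$ modulo $\Z$.

Apply this to the branch locus in $\Sigma_q(5_2)$. The path runs from the trivial representation through abelian ones up to $t=t_0$, and then through irreducible ones up to $t=2a/q$. On the first part $\alpha_2=0$. On the second, $\alpha_1=qt/2$ and $\alpha_2=\lambda/2$. The invariant is therefore $\pm\frac q2f(2a/q)$ modulo $\Z$. Apply Theorem \ref{arith} to $t\mapsto f(2t)$, with $\delta+1$ in place of $\delta$.

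(3) For small $t>0$ there is a hyperbolic cone structure on $S^3$ with angle $2\pi t$ along $K$. Its holonomy moves analytically on an algebraic curve of characters defined over $\overline\Q$. Its volume $v(t)$ satisfies Schl\"afli's formula $v'=-\pi\ell$, where $\ell(t)>0$ is the length of the singular locus and tends to $0$ with $t$. See \cite{CHK} for these facts.

We have $e^{\ell}=\Lambda\bar\Lambda$ for an eigenvalue $\Lambda$ of the longitude, so $e^\ell$ is algebraic over $\Q(\e(t))$. The function $f=-v/(2\pi^2i)$ satisfies $\e(f')=e^\ell$. Its second derivative is purely imaginary and not identically zero. So Theorem \ref{arith} applies to $f$.

For $t=a/q$ the cone structure lifts to $\Sigma_q(K)$ with angle $2\pi a$. Its holonomy is then a representation of $\pi_1\Sigma_q(K)$, and the developing map shows that this representation has volume $q\,v(a/q)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dichotomy}]
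If $\|N\|=0$, apply Theorem \ref{known} (3) to the finite covers of $N$. If $\|N\|>0$, then by Theorem \ref{known} (4) and (2), each set $\vol(\Sigma_q(5_2),G)$ is contained in $\vol(\widetilde N,G)$ for some finite cover $\widetilde N$. Now use Theorem \ref{covers} (1).
\end{proof}

\section{Linear relations at roots of unity}

We show here that the values of a solution of an arithmetic differential system cannot satisfy many linear relations at many roots of unity. Functions of $t$ are viewed locally as functions of $z=\e(t)$, and in this section derivatives are taken with respect to $z$.

\subsection{Statement}
Fix a compact interval $J$ of length $0<|J|<1$, and an open rectangle $U\subset\C$ containing $J$ on which $\e$ is injective. Let $y=(y_1,\dots,y_R)^t$ be a column of holomorphic functions on $U$, linearly independent over $\Q(z)$. Assume that $y'=Ay$ with $A\in M_R(\Q(z))$, and define $A_k\in M_R(\Q(z))$ by $y^{(k)}/k!=A_ky$.

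Let $K_q$ be the quotient of $\Q[z]$ by the $q$-th cyclotomic polynomial. An element $v$ of $K_q^R$ has a value $v(s)\in\C^R$ at each root of unity $s$ of order $q$. Let $\mathcal Q$ be a non-empty finite set of integers $q\ge3$. Put $\Phi=\sum_{q\in\mathcal Q}\varphi(q)$, and let $S$ be the set of roots of unity in $\e(J)$ whose order is in $\mathcal Q$.

\begin{proposition}\label{criterion}
Let $\tau\ge1$ and $0<\eta<1$. Assume the following.

(i) There is $\Delta\in\Z[z]$, without zeros in $\e(U)$, such that $\Delta A\in M_R(\Z[z])$. For each $T\geq1$ there is an integer $D_T\geq1$ such that the matrices $D_T\Delta^TA_k$, $0\le k\le T$, have entries in $\Z[z]$. As $T\to\infty$, these entries are $O(e^{\tau T})$ on the unit circle.

(ii) Each $q\in\mathcal Q$ is the order of a point of $S$, and $|S|\ge(1-\eta/8)|J|\Phi$.

(iii) For each $q\in\mathcal Q$ there is a $K_q$-subspace $W_q\subset K_q^R$ of dimension at least $\eta R$ such that $v(s)y(s)=0$ for all $v\in W_q$ and all $s\in S$ of order $q$.

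Then $\eta^3\Phi\le CR(\tau+\log\Phi)$, where $C$ depends only on $J$ and $U$.
\end{proposition}

In the proof, $c$ and $C$ denote positive constants depending only on $J$ and $U$. We let $T$ tend to infinity, and the constants in $O(\cdot)$ may depend on all the data except $T$. By (i) and (ii), $\Delta$ is invertible in each $K_q$.

\subsection{A zero estimate}
For a row $P\in\Q(z)^R$ put
$$P^{[k]}=\sum_{i+j=k}\frac{P^{(i)}}{i!}A_j,\qquad\text{so that}\quad\frac{(PY)^{(k)}}{k!}=P^{[k]}Y\ \text{ whenever }Y'=AY.$$
A \emph{subsystem} is a non-zero $\Q(z)$-subspace $\mathcal E\subset\Q(z)^R$ stable under $P\mapsto P^{[1]}$. If it has dimension $r$, then $\mathcal E\cap\Q[z]^R$ is a direct summand of $\Q[z]^R$. Its image $\mathcal E_q$ in $K_q^R$ therefore has dimension $r$. Put
$$c_q(\mathcal E)=\dim_{K_q}\mathcal E_q/(\mathcal E_q\cap W_q),\qquad\nu(\mathcal E)=\frac1r\sum_{q\in\mathcal Q}\varphi(q)\,c_q(\mathcal E).$$
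The slope $\nu(\mathcal E)$ takes finitely many values. Fix a subsystem $\mathcal E$ of minimal slope $\nu$, and let $r$ be its dimension. Choose a $\Q[z]$-basis $P_1,\dots,P_r\in\Z[z]^R$ of $\mathcal E\cap\Q[z]^R$. Comparing with the full system, we get $\nu\le(1-\eta)\Phi$.

For $s\in S$, the values $P_j(s)y(s)$ are not all zero. Otherwise every derivative of $P_1y$ would vanish at $s$, which contradicts the independence of the $y_i$. In particular $c_q(\mathcal E)\ge1$ for every $q\in\mathcal Q$, and $\nu>0$.

\begin{lemma}\label{zero}
Let $P\ne0$ be an element of $\mathcal E\cap\Q[z]^R$. Suppose that the image of $P^{[k]}$ in $K_q^R$ lies in $W_q$ for all $k<T$ and all $q\in\mathcal Q$. Then $\deg P\ge\nu T-O(1)$, uniformly in $P$.
\end{lemma}

\begin{proof}
We may assume $T>R$. Let $\mathcal E'$ be the subsystem generated by $P$, and let $r'$ be its dimension. The rows $\Delta^RP^{[k]}$, $0\le k<r'$, form a polynomial matrix of rank $r'$. Write it as $BZ$, where the rows of $Z$ are a basis of $\mathcal E'\cap\Q[z]^R$ and $B$ is a square polynomial matrix. Then $\det B\neq0$ divides a non-zero maximal minor of $BZ$. Hence $\deg\det B\le r'\deg P+O(1)$.

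Let $s$ be any root of unity of order $q\in\mathcal Q$, and put $e=c_q(\mathcal E')$. Choose columns $v_1,\dots,v_{r'}\in\C^R$ such that $Z(s)(v_1,\dots,v_{r'})$ is invertible and $v_1,\dots,v_e$ are annihilated by the values at $s$ of $W_q$. Let $Y_i$ be the local solution of $Y'=AY$ with $Y_i(s)=v_i$. For $i\le e$, the function $PY_i$ vanishes to order at least $T$ at $s$. So the first $e$ columns of $BZ(Y_1,\dots,Y_{r'})$ vanish to order at least $T-R$. It follows that $\det B$ vanishes to order at least $e(T-R)$ at $s$.

Summing over $s$ and using the minimality of $\nu$, we get
$$\deg\det B\ge r'\nu(\mathcal E')(T-R)\ge r'\nu(T-R).$$
The lemma follows from the two bounds.
\end{proof}

\subsection{A sampling estimate}
We use the sampling formula with a Gaussian multiplier; compare \cite{SS}. Fix $\beta=c\eta$ so that $4\beta\le\eta|J|/8$ and the closed rectangle
$$\Omega=\{t:\ {\rm Re}\,t\in J+[-2\beta,2\beta],\ |{\rm Im}\,t|\le\beta\}$$
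is contained in $U$. We may assume $1/\Phi\le\beta/8$, since otherwise Proposition \ref{criterion} is trivial.

\begin{lemma}\label{sampling}
There are at most $(1-3\eta/8)|J|\Phi T$ points $t_j\in\Omega$, and entire functions $\psi_j$, with the following property. If $F$ is holomorphic on $U$ and $|F(t)|\le e^{\pi(1-\eta)\Phi T|{\rm Im}\,t|}$ on $\Omega$, then
$$F(t)-\sum_jF(t_j)\psi_j(t)=O\big(e^{\pi T-c\eta^2\Phi T}\big)$$
for all $t$ within distance $1/\Phi$ of $J$.
\end{lemma}

\begin{proof}
Put $p=(1-\eta/2)\Phi T$, $\kappa=\pi\eta\Phi T/2$ and $a=\kappa/2\beta$. Let $\Gamma\subset\Omega$ be the boundary of a rectangle with horizontal sides on ${\rm Im}\,\zeta=\pm\beta$. Its vertical sides pass through points of $(\Z+\frac12)/p$, one on each side of $J$, at distance between $\beta$ and $2\beta$ from $J$. Let the $t_j$ be the points of $\Z/p$ inside $\Gamma$. Their number is at most $p(|J|+4\beta)\le(1-3\eta/8)|J|\Phi T$. Put
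$$\psi_j(t)=e^{-a(t-t_j)^2}\,\frac{\sin\pi p(t-t_j)}{\pi p(t-t_j)}.$$
By the residue theorem, the difference to be estimated equals
$$\frac{\sin\pi pt}{2\pi i}\int_\Gamma\frac{F(\zeta)\,e^{-a(\zeta-t)^2}}{(\zeta-t)\sin\pi p\zeta}\,d\zeta .$$
On $\Gamma$ we have $|F(\zeta)/\sin\pi p\zeta|\le4e^{-\kappa w}$, where $w=|{\rm Im}\,\zeta|$. Recall that $t$ is within $\beta/8$ of $J$. On the horizontal sides, the logarithm of $e^{-\kappa w}|e^{-a(\zeta-t)^2}|$ is at most $-\kappa\beta+a(9\beta/8)^2$. On the vertical sides it is at most $-\kappa w+a(w+\beta/8)^2-a(7\beta/8)^2$, a convex function of $w\in[0,\beta]$. Both bounds are at most $-\kappa\beta/3$. Finally $|\sin\pi pt|\le e^{\pi T}$.
\end{proof}

\subsection{Proof of Proposition \ref{criterion}}
Put $\tau_1=\tau+\log\Phi$.

\smallskip\noindent{\bf 1. An integral matrix.}
By Lemma \ref{zero} there is an integer $n=\nu T-O(1)$, with $n\le\nu T$, such that no non-zero $\Q$-linear combination of the rows
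$$P=z^iP_j,\qquad0\le i<n,\quad1\le j\le r,$$
satisfies the conditions of that lemma. These rows index the columns of a matrix $\mathcal M$, defined as follows.

For each $q\in\mathcal Q$, fix $\varphi(q)c_q(\mathcal E)$ rational linear forms on $K_q^R$ which vanish on $W_q$ and induce a basis of the $\Q$-dual of $\mathcal E_q/(\mathcal E_q\cap W_q)$. We take them integral on the image of $\Z[z]^R$. The column of $\mathcal M$ indexed by $P$ lists the values of all these forms on the elements $D_T\Delta^TP^{[k]}$, $0\le k<T$, whose images lie in $\mathcal E_q$.

By (i), $\mathcal M$ is an integral matrix. It has $r\nu T$ rows and $rn=r\nu T-O(1)$ columns, and its columns are independent. Hence its singular values satisfy
\begin{equation}\label{lower}
\sigma_1\sigma_2\cdots\sigma_{rn}=\det(\mathcal M^t\mathcal M)^{1/2}\ge1 .
\end{equation}
Since $n\le\Phi T$, Cauchy's inequality on circles of radius $1/\Phi$ bounds $P^{(k)}/k!$ by $O((e\Phi)^T)$ on the unit circle, for $k\le T$. With (i) this gives
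\begin{equation}\label{upper}
\log\sigma_i\le C\tau_1T+O(\log T)\qquad\text{for all }i.
\end{equation}

\smallskip\noindent{\bf 2. Many singular values are small.}
The complexification of $\mathcal E_q/(\mathcal E_q\cap W_q)$ is a direct sum indexed by the roots of unity of order $q$. For $s\in S$ of order $q$, the form $v\mapsto v(s)y(s)$ is well defined on this quotient by (iii). It factors through the summand indexed by $s$, and we saw that it is not zero. So these forms are linearly independent over $\C$, and we complete them to a basis of the dual.

This change of basis does not depend on $T$. It turns $\mathcal M$ into a complex matrix $\mathcal M'$ whose singular values agree with those of $\mathcal M$ up to bounded factors. Among the rows of $\mathcal M'$ are the $|S|T$ rows
\begin{equation}\label{rows}
D_T\Delta(s)^T\,\frac{(Py)^{(k)}(s)}{k!},\qquad s\in S,\quad0\le k<T .
\end{equation}

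For $P=z^iP_j$, the function $F(t)=\e(-nt/2)\,(Py)(t)$ is $O(e^{\pi n|{\rm Im}\,t|})$ on $\Omega$, and $n\le(1-\eta)\Phi T$. So Lemma \ref{sampling} applies to a fixed multiple of $F$. In the rows (\ref{rows}), replace $Py$ by $\e(nt/2)\sum_jF(t_j)\psi_j(t)$, and call the resulting matrix $\mathcal M''$. Cauchy's inequality on the circles $|z-s|=1/\Phi$ gives
$$\log\|\mathcal M'-\mathcal M''\|\le-c\eta^2\Phi T+C\tau_1T+O(\log T).$$
The modified rows are linear combinations of the rows $(F(t_j))_P$, one for each $t_j$. By (ii) and Lemma \ref{sampling},
$${\rm rank}\,\mathcal M''\le r\nu T-|S|T+(1-3\eta/8)|J|\Phi T\le r\nu T-\eta|J|\Phi T/4 .$$
Therefore at least $\eta|J|\Phi T/4-O(1)$ of the $rn$ singular values of $\mathcal M'$ are at most $\|\mathcal M'-\mathcal M''\|$.

\smallskip\noindent{\bf 3. Conclusion.}
Use this bound for those singular values and (\ref{upper}) for the others. Since $rn\le R\Phi T$, inequality (\ref{lower}) gives
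$$0\le CR\Phi\tau_1T^2-c\eta^3\Phi^2T^2+O(T\log T).$$
Divide by $\Phi T^2$ and let $T\to\infty$. \qed

\section{Values of Chern Simons functions at rational points}

This section proves Theorem \ref{arith}. Let $f$ be as in that theorem. If $f''$ were a constant $a$, then $\e(at)$ would be algebraic over $\C(\e(t))$, which forces $a\in\Q$. So $f''$ is not constant. It is an algebraic function of $z=\e(t)$, being the logarithmic derivative of $\e(f')$ for the operator $z\,d/dz$.

\subsection{Independent dilations}
Fix $m\ge1$ and an irrational number $t_*$. There are infinitely many positive integers $k$ with $kt_*\in I+\Z$. Choose $m$ of them, with $k_j>k_1+\dots+k_{j-1}$, and choose integers $n_j$ with $k_jt_*-n_j\in I$. Near $t_*$ define
$$f_j=\frac{(2\pi i)^2}{k_j}f(k_jt-n_j),\qquad\ell_j=2\pi i\,f'(k_jt-n_j),\qquad h_j=k_jf''(k_jt-n_j).$$
Then $z\,df_j/dz=\ell_j$ and $z\,d\ell_j/dz=h_j$. The field $\mathcal F=\Q(z,e^{\ell_1},\dots,e^{\ell_m})$ is a finite extension of $\Q(z)$. It is stable under $d/dz$ and contains the $h_j$.

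\begin{lemma}\label{independent}
The functions $f_1,\dots,f_m,\ell_1,\dots,\ell_m$ are algebraically independent over $\mathcal F$.
\end{lemma}

\begin{proof}
For an algebraic germ $h$, let $d(h)=\deg h/\deg z$. The degrees are taken on any compact Riemann surface on which $z$ and $h$ are meromorphic, and the ratio does not depend on this surface. Counting poles shows that $d$ is subadditive on linear combinations. Moreover $d(h_j)=k_jd(f'')$ and $d(f'')>0$. By the choice of the $k_j$, the functions $1,h_1,\dots,h_m$ are linearly independent over $\C$.

Let $\mathcal C$ be the compact Riemann surface of $\C\mathcal F$, with the zeros and poles of $z,e^{\ell_1},\dots,e^{\ell_m}$ removed. The forms $dz/z,d\ell_1,\dots,d\ell_m$ are linearly independent and have at most simple poles at the punctures. A linear combination of them without periods is holomorphic and exact on the compact surface, hence zero. So the period vectors $(p_0,p_1,\dots,p_m)$ of the loops in $\mathcal C$ span $\C^{m+1}$.

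Continuation along a loop adds $p_0$ to $\log z$, adds $p_j$ to $\ell_j$, and adds $p_j\log z$ plus a constant to $f_j$. Hence the commutator of two loops fixes the $\ell_j$ and, up to a common sign, adds $p_jp_0'-p_j'p_0$ to each $f_j$. These vectors span $\C^m$.

A subgroup of $\C^m$ which spans it is Zariski dense. So continuation along products of commutators shows that, in any polynomial relation over $\mathcal F$, the coefficient of each monomial in the $f_j$ vanishes. These coefficients are polynomials in the $\ell_j$. Continuation along arbitrary loops shows in the same way that they are zero as polynomials.
\end{proof}

\subsection{The differential systems}
Let $v$ be a primitive element of $\mathcal F$ over $\Q(z)$ which is integral over $\Z[z]$, and let $\kappa$ be its degree. Choose a non-zero $\Delta\in\Z[z]$, divisible by $z$ and by the discriminant of the minimal polynomial of $v$, such that $\Delta\,dv/dz$ and the $\Delta h_j/z$ lie in $\Z[z,v]$. Choose $J$ near $t_*$, and a rectangle $U$ as in Section 6, so that $v$ and the $f_j$ are holomorphic on $U$ and $\Delta$ has no zero in $\e(U)$. We also require $k_jJ-n_j\subset I$ for all $j$.

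Let $L\ge1$. For a multi-index $\alpha$ with $|\alpha|\le L$, define functions $y_{\alpha,k}$ by
$$\prod_{j=1}^m(f_j+w\ell_j)^{\alpha_j}=\sum_{k=0}^{|\alpha|}y_{\alpha,k}\,w^k,$$
where $w$ is an indeterminate. Let $y$ be the column of the functions $v^iy_{\alpha,k}$ with $0\le i<\kappa$. Its length satisfies
\begin{equation}\label{R}
R\le\kappa(L+1)\binom{L+m}m .
\end{equation}
Its entries are linearly independent over $\Q(z)$. Indeed, by Lemma \ref{independent} we may regard the $f_j$ and $\ell_j$ as variables. Then $y_{\alpha,k}$ has degree $k$ in the $\ell_j$, and it becomes $\binom{|\alpha|}k\prod f_j^{\alpha_j}$ when we set $\ell_j=f_j$.

From now on, the constants in $O(\cdot)$ are independent of $L$, of $T$, and of the parameter $d$ introduced below.

\begin{lemma}\label{Gsystem}
The column $y$ solves a system $y'=Ay$ which satisfies condition (i) of Proposition \ref{criterion} with $\tau=O(L)$.
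\end{lemma}

\begin{proof}
Let $\epsilon_j$ be the $j$-th unit multi-index. With terms out of range read as zero, we have
$$z\frac{dy_{\alpha,k}}{dz}=(k+1)y_{\alpha,k+1}+\sum_j\alpha_jh_j\,y_{\alpha-\epsilon_j,k-1}.$$
So $y'=Ay$ with $\Delta A\in M_R(\Z[z])$. For a polynomial matrix, add the absolute values of all the coefficients in each row, and let $\|\cdot\|$ be the largest of these sums. Then $\Delta A$ has degree $O(1)$ and norm $O(L)$. The matrices $B_k=k!\,\Delta^kA_k$ satisfy
$$B_{k+1}=\Delta B_k'-k\Delta'B_k+B_k\,\Delta A .$$
Thus they have entries in $\Z[z]$ of degree $O(k)$, and $\|B_{k+1}\|=O(k+L)\|B_k\|$. It follows that $\|\Delta^kA_k\|\le e^{O(k+L)}$.

It remains to bound the denominators. Let $\mathcal O=\Z[z,\Delta^{-1},v]$, and let $\mathcal T$ be the Taylor homomorphism $F\mapsto\sum_kF^{(k)}x^k/k!$. The discriminant is invertible in $\mathcal O$, so Hensel's lemma gives $\mathcal T(\mathcal O)\subset\mathcal O[[x]]$. Integrating $h_j/z$ and then $\ell_j/z$, we get
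$$\mathcal T(\ell_j)=\ell_j+a_j,\qquad\mathcal T(f_j)=f_j+\Lambda\ell_j+b_j,\qquad\Lambda=\log(1+x/z).$$
Modulo $x^{T+1}$, the series $\Lambda,a_j,b_j$ have coefficients in $d_T^{-2}\mathcal O$, where $d_T={\rm lcm}(1,\dots,T)\le3^T$. Now
$$\mathcal T(f_j+w\ell_j)=\big(f_j+(w+\Lambda)\ell_j\big)+(b_j+wa_j).$$
So $\mathcal T(y_{\alpha,k})$ is a combination of the $y_{\alpha',k'}$ whose coefficients are integral polynomials of degree at most $L$ in $\Lambda$ and the $a_j,b_j$. Therefore $d_T^{2L}A_k$ has entries in $\Z[z,\Delta^{-1}]$ for $k\le T$.

Let $c_0$ be the content of $\Delta$ and put $D_T=c_0^Td_T^{2L}$. The polynomial matrix $D_T\Delta^kA_k$ is integral at the primes not dividing $c_0$, by Gauss's lemma. It is integral at the primes $p$ dividing $c_0$, because $B_k$ is integral and the $p$-adic valuation of $k!$ is at most $T$. Finally $D_T\Delta^TA_k$ has norm at most $e^{O(LT)}$.
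\end{proof}

\subsection{Proof of Theorem \ref{arith}}
Fix $\delta$ and $\varepsilon>0$. Choose $m\ge\delta+3$ such that $(m+5)/(m-\delta)\le1+\varepsilon/2$, and make the above constructions for this $m$. For large $d$, let $\mathcal Q$ be the set of integers $q\in[d,2d]$ such that $f(I\cap\frac1q\Z)$ has rank at most $\delta$. It suffices to prove that $|\mathcal Q|=O(d^\varepsilon)$, and we may assume that $\mathcal Q$ is not empty. Put
$$L=\big\lceil4\,m!\,d^{1/(m-\delta)}\big\rceil,\qquad\eta=\frac1{2L+2},\qquad\text{so that}\quad\binom{L+m}m\ge4d\,(L+1)^\delta .$$
We check the hypotheses of Proposition \ref{criterion}. Condition (i) is Lemma \ref{Gsystem}.

The number of reduced fractions $a/q$ in $J$ is $|J|\varphi(q)+O(2^{\omega(q)})$, where $\omega(q)$ is the number of prime factors of $q$. The relative error is $O(d^{-1/2})$, whereas $1/\eta=O(d^{1/3})$. This gives (ii) for large $d$.

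Let $q\in\mathcal Q$. The values of $f_1,\dots,f_m$ at the points of $J\cap\frac1q\Z$ all lie in one $\Q$-vector space of dimension at most $\delta$. So the values at these points of all rational polynomials of degree at most $L$ in $f_1,\dots,f_m$ lie in one space of dimension at most $(L+1)^\delta$. There are at most $2d$ points. Vanishing at all of them therefore imposes at most $2d(L+1)^\delta$ rational linear conditions on such a polynomial $\Pi$. The solutions form a space of dimension at least $\frac12\binom{L+m}m$.

Each function $v^i\,\Pi(f_1,\dots,f_m)$ is a rational combination of the entries $v^iy_{\alpha,0}$ of $y$. Let $W_q$ be the $K_q$-span of the corresponding coefficient vectors, for all solutions $\Pi$ and $0\le i<\kappa$. Its dimension is at least $\frac\kappa2\binom{L+m}m$, which is at least $\eta R$ by (\ref{R}). This is (iii).

Since $\log\Phi=O(L)$, Proposition \ref{criterion} gives
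$$\Phi=O(L^3\cdot L^{m+1}\cdot L)=O\big(d^{(m+5)/(m-\delta)}\big)=O(d^{1+\varepsilon/2}).$$
On the other hand $\varphi(q)\ge d^{1-\varepsilon/2}$ for all $q\in[d,2d]$ when $d$ is large. Hence $|\mathcal Q|=O(d^\varepsilon)$. \qed

\end{document}
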